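\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Remarks}[equation]{Remarks}
\renewcommand{\labelenumi}{(\roman{enumi})}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\def\bA{\mathbf A}\def\bB{\mathbf B}\def\bD{\mathbf D}\def\bH{\mathbf H}
\def\bL{\mathbf L}\def\bM{\mathbf M}\def\bN{\mathbf N}\def\bP{\mathbf P}
\def\bS{\mathbf S}\def\bU{\mathbf U}\def\bZ{\mathbf Z}
\def\C{\mathbb C}\def\cD{\mathcal D}\def\cG{\mathcal G}\def\cL{\mathcal L}
\def\o{\mathfrak o}\def\p{\mathfrak p}
\def\la{\langle}\def\ra{\rangle}\def\bs{\backslash}
\def\l{\lambda}\def\th{\theta}\def\ph{\varphi}\def\s{\sigma}
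\def\gl{{{}^g\lambda}}

\begin{document}

\title{Harish-Chandra theory for linear algebraic groups over\\ finite fields and reductive groups over finite rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Mackey formula for the Harish-Chandra functors of Crisp, Meir and Onn, for every linear algebraic group over a finite field. The irreducible representations then fall into Harish-Chandra series, each parametrized by projective representations of a relative Weyl group. This applies to reductive groups over finite local rings, with no restriction on the residue field or the length. For the general linear groups it shows that the whole representation ring is a PSH-algebra.
\end{abstract}

\section*{Introduction}

Let $\o$ be the ring of integers of a nonarchimedean local field, $\p$ its maximal ideal, and $\cG$ a split reductive group over $\o$. The smooth representations of $\cG(\o)$ are built from those of the finite groups $\cG(\o/\p^r)$. When $r=1$, Harish-Chandra theory reduces their classification to that of the cuspidal representations, and its foundation is the Mackey formula. When $r>1$ the double cosets of a parabolic subgroup are no longer indexed by the Weyl group, and ordinary parabolic induction has no such formula. Building on Dat's parahoric induction~\cite{D}, Crisp, Meir and Onn~\cite{CMO1} proposed to use instead the image of the standard intertwining operator between the representations induced from two opposite parabolic subgroups. They set the problem of developing Harish-Chandra theory for these functors, so as to describe all representations by cuspidal ones and Weyl group combinatorics.

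The cases we know to have been settled are due to the same authors. In~\cite{CMO1} they prove the Mackey formula for the Siegel Levi subgroup of $Sp_4(\o/\p^2)$, show that it fails there for Dat's functors, and treat the Iwahori subgroup of $GL_n$. The principal series of $GL_n$ is dealt with in~\cite{CMO2}. In~\cite{CMO3} they show that the ring formed by the representations of all the groups $GL_n(\o)$ contains a large PSH-algebra in the sense of Zelevinsky~\cite{Z}; the Hopf axiom for the whole ring amounts to the Mackey formula. Scalar product formulae are also known for cohomological induction under genericity hypotheses (see~\cite{Y}), but these concern different functors.

\medskip

In this paper we solve the problem in general. It is best to forget the ring, and to consider an arbitrary linear algebraic group $\bH$ over a finite field $k$; the groups $\cG(\o/\p^r)$ arise in this way through the Greenberg functor. A cocharacter $\l$ of $\bH$ has a centralizer $\bL_\l$, and gives an induction functor $i_\l$ and a restriction functor $r_\l$ between the complex representations of $\bL_\l(k)$ and $\bH(k)$. We show (Theorem~\ref{mackey}) that
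$$
r_\mu\circ i_\l\ \simeq\ \bigoplus_g\ i_{\gl}\circ r_\mu\circ\mathrm{Ad}(g),
$$
where $g$ runs over the $(\bL_\mu(k),\bL_\l(k))$-double cosets for which $\gl$ commutes with $\mu$. For $\cG(\o/\p^r)$ these are the usual double cosets in the Weyl group. It follows that the functors depend only on the Levi subgroup, and that every irreducible representation has a unique cuspidal support (Corollary~\ref{series}). The endomorphism algebra of an induced cuspidal representation is a twisted group algebra of the relative Weyl group (Theorem~\ref{hecke}). No hypothesis is made on $k$ or on $\bH$.

The method has a parallel in the construction of covers by Goldberg, Kutzko and Stevens~\cite{GKS}. There, one first reaches a Heisenberg group in which two opposite unipotent parts are dual to one another \cite[Lemma~2.2]{GKS}. One then shows that an intertwining operator is invertible because it lies in a two-dimensional Hecke algebra and its square has non-zero constant term \cite[Lemmas~2.9,~2.12]{GKS}, an argument going back to Borel~\cite{Bo1} which we use in Lemma~\ref{wall}. We show that every representation of $\bH(k)$ can be brought into this situation. The reduction uses multiplicative local systems, in the manner of Boyarchenko and Drinfeld~\cite{By,BD}, and the compatibility of the functors with Clifford theory from~\cite{CMO1}. Our treatment of the Hecke algebras follows the pattern of Howlett and Lehrer~\cite{HL1,HL2}.

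\medskip

The paper is arranged as follows. In~\S\ref{S1} we collect what is needed on cocharacters, on the functors, and on characters of unipotent groups. The Heisenberg situation is studied in~\S\ref{S2.1}, and in~\S\ref{S2.2} the general case is reduced to it. The Hecke algebras are determined in~\S\ref{S2.3}. Finally, in~\S\ref{S2.4}, we specialize to groups over finite rings, and classify the irreducible representations of $GL_n$ in terms of the cuspidal ones.

\section{Preliminaries}\label{S1}

Let $k$ be a finite field with $q$ elements, of characteristic $p$, and let $k_n$ be its extension of degree $n$. An \emph{algebraic group} is a smooth affine group over $k$, not necessarily connected. Its subgroups are closed and smooth, and subgroups and cocharacters are defined over $k$. We use a bold letter for an algebraic group and the ordinary letter for its group of $k$-points. Throughout, $\bH$ is an algebraic group and $\bN$ is the unipotent radical of $\bH^\circ$.

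Representations are complex and finite-dimensional, and $\la\pi,\pi'\ra_H=\dim\Hom_H(\pi,\pi')$. For a subgroup $J$ of $H$ and a linear character $\ph$ of $J$, we write $e_J$ and $e_\ph$ for the idempotents of $\C[J]$ attached to the trivial character and to $\ph$. If $\pi$ is a representation of a subgroup $H'$ of $H$, then $\pi_\ph$ is the subspace on which $J\cap H'$ acts through $\ph$. We say that $\pi$ \emph{lies over} $\ph$ if $\pi=\pi_\ph$.

\subsection{Cocharacters}\label{S1.1}

Let $\l$ be a cocharacter of $\bH$. The elements $h$ for which $\l(t)h\l(t)^{-1}$ has a limit as $t\to0$ form a subgroup $\bP_\l=\bL_\l\ltimes\bU_\l$. Here $\bL_\l$ is the centralizer of $\l$, and $\bU_\l$ is the connected unipotent group on which the limit is $1$. We call the groups $\bL_\l$ \emph{Levi subgroups}. The centralizer of a split torus $\bS$ is $\bL_\l$, for every $\l\in X_*(\bS)$ outside finitely many hyperplanes. We use the following standard facts (see \cite[\S2.1]{CGP}, \cite[\S\S19--21]{Bo2}), together with Lang's theorem.

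\begin{itemize}
\item[(C1)] Let $\bB$ be a connected unipotent subgroup normalized by $\l$. Then $\bB\cap\bU_{-\l}$, $\bB\cap\bL_\l$ and $\bB\cap\bU_\l$ are connected, and their Lie algebras are the parts of $\Lie\bB$ of negative, zero and positive weight. Multiplication, in any order, is an isomorphism of varieties from their product to $\bB$.
\item[(C2)] Let $\bD$ be a connected unipotent normal subgroup. Then $H/D=(\bH/\bD)(k)$, and $L_\l$, $U_\l$ map onto the corresponding subgroups of $H/D$. A homomorphism from a split torus to $\bH/\bD$ lifts to $\bH$, uniquely up to conjugation by $D$.
\item[(C3)] The unipotent radical of $\bL_\l^\circ$ is $\bN\cap\bL_\l$.
\item[(C4)] Suppose that $\l$ and $\mu$ commute. Then
$$
P_\l\cap P_\mu=(L_\l\cap L_\mu)(L_\l\cap U_\mu)(U_\l\cap L_\mu)(U_\l\cap U_\mu).
$$
If $\nu=m\l+\mu$ with $m$ large, then $\bL_\nu=\bL_\l\cap\bL_\mu$ and $\bU_\nu=\bU_\l(\bL_\l\cap\bU_\mu)$.
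\end{itemize}

For any two cocharacters $\l,\mu$, we put
$$
\cD=\cD(\mu,\l)=\{g\in H:\gl\hbox{ commutes with }\mu\}.
$$
This is a union of $(L_\mu,L_\l)$-double cosets.

\begin{Lemma}\label{bruhat}
\begin{enumerate}
\item $H=U_\mu N\cD\, U_\l$.
\item Let $\bA$ be a connected unipotent normal subgroup. Distinct $(L_\mu,L_\l)$-double cosets in $\cD$ lie in distinct $(P_\mu A,P_\l A)$-double cosets.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Let $g\in H$. In the reductive group $\bH^\circ/\bN$, the parabolic subgroups attached to $\mu$ and $\gl$ contain a common maximal split torus. Each of the two cocharacters can be moved into this torus by the unipotent radical of its own parabolic subgroup. So, after changing $g$ within $U_\mu gU_\l$, the cocharacters $\gl$ and $\mu$ commute modulo $\bN$. By (C2) they lift to a commuting pair $(\l_1,\mu)$, and $\l_1={}^{ng}\l$ for some $n\in N$.

(ii) We may suppose that $\l$ and $\mu$ commute and that $g\in\cD\cap P_\mu AP_\l$. We must show that the pairs $(\gl,\mu)$ and $(\l,\mu)$ are conjugate. By (C2), applied to homomorphisms from a torus of rank two, we may assume $\bA=1$. Then $(\gl,\mu)$ is conjugate to a commuting pair $(\l',\mu')$, with $\l'$ conjugate to $\l$ under $P_\l$ and $\mu'$ conjugate to $\mu$ under $P_\mu$.

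Now $\mu$ and $\mu'$ are cocharacters of $\bP_\l\cap\bP_\mu$ which agree modulo $\bP_\l\cap\bU_\mu$. Conjugating by an element of $P_\l\cap U_\mu$, we may therefore assume $\mu'=\mu$. Then $\l$ and $\l'$ are cocharacters of $\bL_\mu\cap\bP_\l$ which agree modulo $\bL_\mu\cap\bU_\l$, so they are conjugate under $L_\mu$.
\end{proof}

\subsection{Induction and restriction}\label{S1.2}

Write $e_\l=e_{U_\l}$. Following~\cite{CMO1}, for representations $\rho$ of $L_\l$ and $\pi$ of $H$, we put
$$
i_\l(\rho)=\C[H]e_\l e_{-\l}\otimes_{\C[L_\l]}\rho,\qquad
r_\l(\pi)=e_\l e_{-\l}\,\pi .
$$
Since $\C[H]$ is semisimple, these functors are adjoint. We use the same notation inside any algebraic subgroup containing the image of $\l$. In the situation of (C4) the idempotents of $L_\l$ commute with $e_{\pm\l}$, so that
\begin{equation}\label{trans}
r_\mu\circ r_\l= r_{m\l+\mu}\qquad\hbox{for large }m.
\end{equation}
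We call $\pi$ \emph{cuspidal} if $r_\l(\pi)=0$ for every non-central cocharacter $\l$ of $\bH$.

\begin{Lemma}[{cf.~\cite[\S3]{CMO1}}]\label{clifford}
Let $\bB$ be a connected unipotent normal subgroup, and let $\ph$ be a linear character of $B$ which is trivial on $B\cap U_{\pm\l}$. Let $H'$ be the stabilizer of $\ph$ in $H$. Define $i'_\l$ and $r'_\l$ as above, using $H'$, $H'\cap L_\l$ and $H'\cap U_{\pm\l}$.
\begin{enumerate}
\item For every representation $\pi$ of $H$, we have $r_\l(\pi)_\ph\simeq r'_\l(\pi_\ph)$ as representations of $H'\cap L_\l$.
\item If $\rho'$ is a representation of $H'\cap L_\l$ over $\ph$, then $i'_\l(\rho')$ lies over $\ph$, and
$$
i_\l\bigl(\Ind_{H'\cap L_\l}^{L_\l}\rho'\bigr)\simeq\Ind_{H'}^H i'_\l(\rho').
$$
\end{enumerate}
\end{Lemma}

\begin{proof}
Put $U=U_\l$, $V=U_{-\l}$, $U'=H'\cap U$ and $V'=H'\cap V$. Let $e_0$ be the idempotent attached to the restriction of $\ph$ to $B\cap L_\l$. It commutes with $e_U$ and $e_V$, and $e_{B\cap U}e_0e_{B\cap V}=e_\ph$ by (C1). Hence
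$$
r_\l(\pi)_\ph=e_0e_Ue_V\pi=e_Ue_\ph e_V\pi .
$$
For $v\in\pi_\ph$ we have $e_\ph e_Vv=(V:V')^{-1}e_{V'}v$, and likewise for $U$. The first relation gives $e_\ph e_V\pi=e_{V'}\pi_\ph$. The second, together with $e_U=e_Ue_{U'}$, shows that $e_\ph$ maps $e_Ue_{V'}\pi_\ph$ isomorphically onto $e_{U'}e_{V'}\pi_\ph$. This proves (i).

Applying (i) to $H'$, we see that an irreducible representation $\pi'$ with $r'_\l(\pi')_\ph\ne0$ lies over $\ph$. Both assertions of (ii) now follow by adjunction.
\end{proof}

\subsection{Geometric characters}\label{S1.3}

Fix a prime $\ell\ne p$ and an isomorphism $\overline{\mathbb Q}_\ell\simeq\C$. Let $\bB$ be a connected unipotent group. A \emph{geometric character} of $\bB$ is a family of characters $\th_n$ of the groups $\bB(k_n)$ which are the Frobenius traces of a single rank one local system $\cL$ on $\bB$. By the Chebotarev theorem, $\cL$ is determined by the family and is multiplicative. We need three facts.

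\begin{itemize}
\item[(G1)] The local system $\cL$ is trivialized by the Lang cover. Thus if one $\th_n$ is trivial then $\cL$ is geometrically trivial, and in that case all the $\th_n$ are trivial. In particular the family is determined by $\th=\th_1$, and we identify the two. If $\bB$ is commutative, every character of $B$ is geometric.
\item[(G2)] (Boyarchenko \cite[Proposition~7.7]{By}.) Let $\bA$ be a connected subgroup of $\bB$ containing $[\bB,\bB]$. A multiplicative local system on $\bA$ extends to a multiplicative local system on $\bB$ if its pullback under the commutator map $\bB\times\bB\to\bA$ is trivial.
\item[(G3)] Given a rank one local system on $X\times\bB$, the points of $X$ over which it is geometrically trivial form a constructible set. Indeed, this set is the support of the top direct image with compact supports.
\end{itemize}

A constructible subgroup is closed. So if $\bB$ is normal in $\bH$ and $\ph$ is a geometric character of $\bB$, then (G1) and (G3) give a subgroup $\bH^\ph$ such that $\bH^\ph(k_n)$ is the stabilizer of $\ph_n$ in $\bH(k_n)$, for every $n$.

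\begin{Lemma}\label{fixed}
A cocharacter $\l$ takes values in $\bH^\ph$ if and only if $\ph$ is trivial on $B\cap U_\l$ and $B\cap U_{-\l}$.
\end{Lemma}

\begin{proof}
Suppose $\l$ takes values in $\bH^\ph$. Choose $n$ and $t\in k_n^\times$ such that $\l(t)$ centralizes no non-trivial element of $\bU_{\pm\l}$. The map $u\mapsto u^{-1}\l(t)u\l(t)^{-1}$ is injective, hence bijective, on each of the finite groups $(\bB\cap\bU_{\pm\l})(k_n)$. So $\ph_n$ is trivial on these groups, and (G1) gives the result.

Conversely, (G1) shows that every $\ph_n$ is trivial on $(\bB\cap\bU_{\pm\l})(k_n)$. By (C1), $\ph_n$ is then fixed by $\l(k_n^\times)$.
\end{proof}

\section{The Mackey Formula and Hecke Algebras}\label{S2}

A \emph{triple} $(\bH,\bA,\th)$ consists of an algebraic group $\bH$, a connected unipotent normal subgroup $\bA$, and a geometric character $\th$ of $\bA$ with $\bH^\th=\bH$. By Lemma~\ref{fixed}, $\th$ is trivial on $A\cap U_\l$ for every $\l$. We call a subgroup $\bB$ \emph{isotropic} if it is connected and normal in $\bH$, if $\bA\subset\bB\subset\bN$ and $[\bB,\bB]\subset\bA$, and if $\th_n([x,y])=1$ for all $n$ and all $x,y\in\bB(k_n)$. We will enlarge $\bA$ by isotropic subgroups for as long as this is possible, and we begin with the case in which it is not.

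\subsection{Non-degenerate triples}\label{S2.1}

Suppose that $\bN/\bA$ is commutative. Then $\beta(x,y)=\th([x,y])$ is an alternating bicharacter on $N/A$. For a cocharacter $\l$, we have $N/A=N_-\times N_0\times N_+$ by (C1). Since $[N\cap P_\l,N\cap U_\l]\subset A\cap U_\l$, the factor $N_+$ is orthogonal to $N_0\times N_+$; similarly $N_-$ is orthogonal to $N_0\times N_-$.

We call the triple \emph{non-degenerate} if $\bN/\bA$ is commutative and, for every $\l$, the radical of $\beta$ meets $N_+$ trivially. In that case $N_+$ and $N_-$ are dual under $\beta$. Using (C3), we see that $(\bL_\l,\bA\cap\bL_\l,\th)$ is again non-degenerate.

\begin{Lemma}\label{terminal}
If $\bA$ is the only isotropic subgroup, then the triple is non-degenerate.
\end{Lemma}

\begin{proof}
Let $\bZ/\bA$ be the identity component of the centre of $\bN/\bA$. The map $(x,y)\mapsto\th_n([x,y])$ is a bicharacter on $\bN(k_n)\times\bZ(k_n)$. By (G1) and (G3), its left kernel is $\bZ^\perp(k_n)$, for a subgroup $\bZ^\perp$ independent of $n$. This subgroup contains $\bA$ and is normal in $\bH$.

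Put $\bD_0=(\bZ^\perp)^\circ$ and $\bD_{i+1}=[\bN,\bD_i]\bA$. These are connected normal subgroups of $\bH$, equal to $\bA$ for large $i$. If $\bD_0\ne\bA$, the last of them which differs from $\bA$ lies in both $\bZ$ and $\bZ^\perp$. It is then isotropic, contrary to hypothesis. So $\bZ^\perp/\bA$ is finite, of order $c$ say.

The group $\bN(k_n)/\bZ^\perp(k_n)$ embeds in the dual of $(\bZ/\bA)(k_n)$. Therefore $q^{n\dim\bN}\le c\,q^{n\dim\bZ}$ for all $n$, and $\bZ=\bN$. The radical of $\beta$ now lies in the finite normal subgroup $\bZ^\perp/\bA$ of $\bH/\bA$. This subgroup is centralized by every cocharacter, so it meets every $N_+$ trivially.
\end{proof}

For the rest of this subsection, $(\bH,\bA,\th)$ is non-degenerate. A representation $\rho$ of $L_\l$ over $\th$ extends to a representation $\tilde\rho$ of $P_\l A$ on which $U_\l$ acts trivially and $A$ acts by $\th$. Put $I_\l(\rho)=\Ind_{P_\l A}^H\tilde\rho$. On representations over $\th$, the functor $I_\l$ is adjoint to $\pi\mapsto\pi^{U_\l}$.

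\begin{Proposition}\label{naive}
Let $\rho$ and $\s$ be representations of $L_\l$ and $L_\mu$ over $\th$. Then
$$
\la I_\l(\rho),I_\mu(\s)\ra_H=\sum_{g\in L_\mu\bs\cD/L_\l}
\bigl\la({}^g\rho)^{L_{\gl}\cap U_\mu},\ \s^{L_\mu\cap U_{\gl}}\bigr\ra_{L_{\gl}\cap L_\mu}.
$$
\end{Proposition}

\begin{proof}
The left side is the sum, over $g\in P_\mu A\bs H/P_\l A$, of the intertwining numbers of ${}^g\tilde\rho$ and $\tilde\s$ on ${}^g(P_\l A)\cap P_\mu A$.

Suppose first that $g\in\cD$. By (C2) this intersection is $(P_{\gl}\cap P_\mu)A$, and by (C4) the intertwining number is the term displayed. In view of Lemma~\ref{bruhat}(ii), it remains to see that a double coset which does not meet $\cD$ contributes nothing.

By Lemma~\ref{bruhat}(i), after conjugating $(\l,\rho)$, we may assume that $\l$ and $\mu$ commute and that $g\in N$. The commutative group $N/A$ is the product of nine factors, indexed by the signs of the weights of $\l$ and $\mu$. All but one of them can be absorbed into $P_\mu$ or $P_\l$, so we may take $g\in N\cap U_{-\l}\cap U_{-\mu}$. As the double coset does not meet $\cD$, we have $g\notin A$.

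Now $g$ is orthogonal to every factor except the image of $N\cap U_\l\cap U_\mu$. By non-degeneracy, there is an $x$ in the latter group with $\beta(x,g)\ne1$. This element lies in ${}^g(P_\l A)\cap P_\mu A$. It acts trivially in $\tilde\s$, and by the scalar $\beta(x,g)^{\pm1}$ in ${}^g\tilde\rho$. So the intertwining number is zero.
\end{proof}

We now fix a Levi subgroup $\bL$ and an irreducible representation $\rho$ of $L$ over $\th$ such that
\begin{equation}\label{ucusp}
\rho^{L\cap U_\mu}=0\qquad\hbox{for every non-central cocharacter $\mu$ of }\bL .
\end{equation}
Let $\bS$ be the maximal central split torus of $\bL$, so that $\bL$ is the centralizer of $\bS$. Let $W(\bL,\rho)$ be the stabilizer of $(\bL,\rho)$ in $H$, modulo $L$. It is a finite group acting faithfully on $\mathfrak a=X_*(\bS)\otimes\mathbb R$.

The kernels of the non-zero weights of $\bS$ on $\Lie\bH$ will be called \emph{walls}; they divide $\mathfrak a$ into \emph{chambers}. Each chamber $C$ contains a cocharacter $\nu$ with $\bL_\nu=\bL$. By (C1) the group $U_C=U_\nu$ depends only on $C$, and we write $I_C=I_\nu(\rho)$.

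In Proposition~\ref{naive}, with $\l=\mu=\nu$ and $\s=\rho$, condition~\eqref{ucusp} kills every term except those for which $g$ normalizes $\bL$. Hence
\begin{equation}\label{dimend}
\dim\End_H(I_C)=|W(\bL,\rho)| .
\end{equation}

We realize $I_C$ as a space of functions on $H$, with its natural inner product, and define $J_{C'C}:I_C\to I_{C'}$ by
$$
(J_{C'C}f)(h)=|U_{C'}|^{-1}\sum_{u\in U_{C'}}f(uh).
$$
Then $J_{C'C}^*=J_{CC'}$. Also $J_{C'C}\ne0$: if $f$ is supported on $LU_CA$, then $(J_{C'C}f)(1)$ is a positive multiple of $f(1)$. If no wall separates $C'$ from both $C$ and $C''$, then (C1) gives $U_{C'}=(U_{C'}\cap U_C)(U_{C'}\cap U_{C''})$, and so
\begin{equation}\label{gallery}
J_{C''C'}J_{C'C}=J_{C''C}.
\end{equation}

For $w\in W(\bL,\rho)$, choose a representative $\dot w$ and a unitary equivalence $a_w$ from ${}^{\dot w}\rho$ to $\rho$. The formula $(n_wf)(h)=a_wf(\dot w^{-1}h)$ defines unitary maps $n_w:I_C\to I_{wC}$. They satisfy $n_wJ_{C'C}=J_{wC',wC}\,n_w$ and $n_wn_{w'}\sim n_{ww'}$, where $\sim$ means equality up to a non-zero scalar. The endomorphism
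$$
T_w=J_{C,wC}\,n_w
$$
of $I_C$ is non-zero, and is supported on the double coset of $\dot w$. By Lemma~\ref{bruhat}(ii) and~\eqref{dimend}, the $T_w$ form a basis of $\End_H(I_C)$.

\begin{Lemma}[{cf.~\cite[Lemmas~2.9,~2.12]{GKS}}]\label{wall}
Let $C,C'$ be adjacent chambers. Then $J_{C'C}$ is invertible. More precisely, one of the following holds, and which one depends only on the wall between them:
\begin{enumerate}
\item $J_{CC'}J_{C'C}$ is a positive scalar;
\item $J_{CC'}J_{C'C}$ is not a scalar, $W(\bL,\rho)$ contains a reflection $s$ in the wall, and a multiple of $T_s$ is diagonalizable with spectrum $\{q_s,-1\}$, for some real $q_s>1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose a cocharacter $\xi$ in general position in the common face, so that $\bM=\bL_\xi$ is the centralizer of the subtorus of $\bS$ corresponding to the wall. By induction in stages, $I_C$, $I_{C'}$ and $J_{C'C}$ are obtained by applying $I_\xi$ to the analogous objects for $\bM$. So we may assume $\bH=\bM$. Then $W(\bL,\rho)$ fixes the wall pointwise, and has order at most two. If it is trivial, (i) follows from~\eqref{dimend} and $J_{C'C}\ne0$.

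Otherwise $W(\bL,\rho)=\{1,s\}$, with $sC=C'$, and $\{1,T_s\}$ is a basis of $\End_H(I_C)$. Since $n_s^*\sim n_s$, we have $T_s^*\sim T_s$. Multiplying $n_s$ by a scalar of modulus one, we may assume $T_s^*=T_s$. Then
$$
J_{CC'}J_{C'C}=T_s^2=c+d\,T_s,\qquad c,d\in\mathbb R .
$$
The operator $T_s$ has trace zero, because it is supported off the trivial double coset. Taking traces gives $c>0$, so $T_s$ is invertible, and hence so is $J_{C'C}$.

If $d=0$ we are in case (i). If $d\ne0$, the two eigenvalues of $T_s$ have opposite signs and different absolute values, and we are in case (ii).
\end{proof}

\begin{Proposition}\label{HL}
Let $\l$ be any cocharacter. For every representation $\pi$ of $H$ over $\th$ we have $r_\l(\pi)=\pi^{U_\l}$. Hence $i_\l\simeq I_\l$ on representations over $\th$.
\end{Proposition}

\begin{proof}
It is enough to show, for every $\l$, that $e_{-\l}$ is injective on $\pi^{U_\l}$. Suppose that its kernel $K$, a representation of $L_\l$, is non-zero. Choose a cocharacter $\mu$ of $\bL_\l$ with $K^{L_\l\cap U_\mu}\ne0$ and with $\bL=\bL_\l\cap\bL_\mu$ minimal. By (C4) and minimality, an irreducible $L$-subspace $\rho$ of $K^{L_\l\cap U_\mu}$ satisfies~\eqref{ucusp}.

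For large $m$, let $C$ and $C'$ be the chambers containing $m\l+\mu$ and $-m\l+\mu$. Then $\rho$ is contained in $\pi^{U_C}$ and is killed by $e_{U_{C'}}$. On the other hand, $J_{CC'}$ is invertible, by~\eqref{gallery} and Lemma~\ref{wall}. By Frobenius reciprocity, this says that $e_{U_{C'}}:\pi^{U_C}\to\pi^{U_{C'}}$ is bijective on the $\rho$-isotypic components, a contradiction.

The last assertion follows by adjunction, since $i_\l$ preserves the property of lying over $\th$, by Lemma~\ref{clifford}(ii).
\end{proof}

\subsection{The Mackey formula}\label{S2.2}

We return to an arbitrary triple $(\bH,\bA,\th)$. We say that it \emph{satisfies the Mackey formula} if
\begin{equation}\label{M}
\la i_\l(\rho),i_\mu(\s)\ra_H=\sum_{g\in L_\mu\bs\cD/L_\l}
\la r_\mu({}^g\rho),r_{\gl}(\s)\ra_{L_{\gl}\cap L_\mu}
\end{equation}
for all cocharacters $\l,\mu$ and all representations $\rho$ of $L_\l$ and $\s$ of $L_\mu$ over $\th$. A non-degenerate triple does so: this is Proposition~\ref{naive}, combined with Proposition~\ref{HL} for $\bH$ and for its Levi subgroups.

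Let $\bB$ be an isotropic subgroup, and let $\Theta$ be the set of linear characters of $B$ which extend $\th$. By the Chebotarev theorem, the hypothesis of (G2) holds, so one element of $\Theta$ is geometric. The others are its twists by characters of $B/A$, and are geometric by (G1). Thus each $\ph\in\Theta$ gives a triple $(\bH^\ph,\bB,\ph)$.

Let $\Theta^\l$ be the set of $\ph\in\Theta$ such that $\l$ takes values in $\bH^\ph$. The group $B/\ker\th$ is abelian. By (C1), it is the direct product of the images of $B\cap U_{-\l}$, $B\cap L_\l$ and $B\cap U_\l$. So, by Lemma~\ref{fixed}, restriction identifies $\Theta^\l$ with the set of characters of $B\cap L_\l$ which agree with $\th$ on $A\cap L_\l$. A representation $\rho$ of $L_\l$ over $\th$ therefore decomposes as
$$
\rho=\bigoplus_{\ph\in\Theta^\l}\rho_\ph .
$$
If $\rho$ is irreducible and $\rho_\ph\ne0$, then $\rho$ is induced from the irreducible representation $\rho_\ph$ of $L_\l\cap H^\ph$. When $\l$ and $\mu$ commute, there is a similar decomposition for $L_\l\cap L_\mu$, indexed by $\Theta^\l\cap\Theta^\mu$.

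\begin{Lemma}\label{step}
If $(\bH^\ph,\bB,\ph)$ satisfies the Mackey formula for every $\ph\in\Theta$, then so does $(\bH,\bA,\th)$.
\end{Lemma}

\begin{proof}
We may take $\rho$ and $\s$ irreducible. Choose $\ph\in\Theta^\l$ and $\psi\in\Theta^\mu$ with $\rho_\ph\ne0$ and $\s_\psi\ne0$. Write $m$ for the right side of~\eqref{M}.

For $g\in\cD$ put $L_g=L_{\gl}\cap L_\mu$. For $\chi\in\Theta^{\gl}\cap\Theta^\mu$ put
$$
F(g,\chi)=|L_g\cap H^\chi|\;\bigl\la r'_\mu(({}^g\rho)_\chi),\,r'_{\gl}(\s_\chi)\bigr\ra_{L_g\cap H^\chi},
$$
where the primed functors are formed inside $H^\chi$. The double coset of $g$ has $|L_\l||L_\mu|/|L_g|$ elements. So Clifford theory and Lemma~\ref{clifford}(i), applied in $\bL_{\gl}$ and $\bL_\mu$, give
$$
|L_\l||L_\mu|\,m=\sum_{g\in\cD}|L_g|\,\la r_\mu({}^g\rho),r_{\gl}(\s)\ra_{L_g}=\sum_{g,\chi}F(g,\chi).
$$
Here $F(g,\chi)=0$ unless $\chi\in gL_\l\ph\cap L_\mu\psi$.

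If $\ph$ and $\psi$ are not conjugate under $H$, it follows that $m=0$. The left side of~\eqref{M} then vanishes too, by Lemma~\ref{clifford}(ii).

Otherwise we may conjugate $(\l,\rho)$ so that $\ph=\psi$. Put $H'=H^\ph$, $L'_\l=L_\l\cap H'$ and $L'_\mu=L_\mu\cap H'$. The map
$$
(l',h,l)\longmapsto(l'hl^{-1},\,l'\ph)
$$
sends $L_\mu\times(\cD\cap H')\times L_\l$ onto the set of pairs $(g,\chi)$ with $g\in\cD$ and $\chi\in gL_\l\ph\cap L_\mu\ph$. Each fibre has $|L'_\l||L'_\mu|$ elements, and $F(l'hl^{-1},l'\ph)=F(h,\ph)$. Hence
$$
m=\frac1{|L'_\l||L'_\mu|}\sum_{h\in\cD\cap H'}F(h,\ph).
$$
This is the right side of~\eqref{M} for $\bH^\ph$, $\rho_\ph$ and $\s_\ph$. By hypothesis it equals $\la i'_\l(\rho_\ph),i'_\mu(\s_\ph)\ra_{H'}$. By Lemma~\ref{clifford}(ii) and Clifford theory, this is $\la i_\l(\rho),i_\mu(\s)\ra_H$.
\end{proof}

We can now prove the main result.

\begin{Theorem}\label{mackey}
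Let $\bH$ be any linear algebraic group over a finite field, and let $\l,\mu$ be cocharacters of $\bH$. There is an isomorphism of functors
$$
r_\mu\circ i_\l\ \simeq\bigoplus_{g\in L_\mu\bs\cD(\mu,\l)/L_\l} i_{\gl}\circ r_\mu\circ\mathrm{Ad}(g),
$$
where, on the right, $r_\mu$ is formed in $\bL_{\gl}$ and $i_{\gl}$ in $\bL_\mu$.
\end{Theorem}

\begin{proof}
We show that every triple satisfies the Mackey formula, by induction on $\dim\bH/\bA$. If there is an isotropic subgroup $\bB\ne\bA$, then $\dim\bH^\ph/\bB<\dim\bH/\bA$ and Lemma~\ref{step} applies. If there is none, the triple is non-degenerate by Lemma~\ref{terminal}.

Taking $\bA=1$, we obtain~\eqref{M} for all $\rho$ and $\s$. Thus the two functors agree on isomorphism classes. As they are linear functors between semisimple categories, they are isomorphic.
\end{proof}

A \emph{cuspidal pair} $(\bL,\rho)$ consists of a Levi subgroup and an irreducible cuspidal representation of $L$. We define $W(\bL,\rho)$ as before.

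\begin{Corollary}\label{series}
\begin{enumerate}
\item Up to isomorphism, $i_\l$ and $r_\l$ depend only on $\bL=\bL_\l$. We may therefore denote them by $i_\bL$ and $r_\bL$.
\item Every irreducible representation of $H$ occurs in $i_\bL(\rho)$ for a cuspidal pair $(\bL,\rho)$, which is unique up to $H$-conjugacy.
\item For a cuspidal pair, $\dim\End_H(i_\bL(\rho))=|W(\bL,\rho)|$.
\end{enumerate}
\end{Corollary}

\begin{proof}
(i) Suppose $\bL_\l=\bL_{\l'}=\bL$. We may assume $\bL\ne\bH$ and, by noetherian induction, that the result holds in $\bL$ and its conjugates. The cocharacters $\gl$ and $\mu$ commute if and only if either one takes values in the centralizer of the other. So $\cD(\mu,\l)$ depends only on $\bL_\l$ and $\bL_\mu$. By~\eqref{M}, the four inner products between $i_\l(\rho)$ and $i_{\l'}(\rho)$ are equal. Thus their difference has norm zero.

(ii), (iii) Given $\pi$, choose $\bL_\l$ minimal with $r_\l(\pi)\ne0$. By~\eqref{trans}, the constituents of $r_\l(\pi)$ are cuspidal. If $\rho$ and $\s$ are cuspidal, the term of~\eqref{M} indexed by $g$ vanishes unless $\bL_{\gl}=\bL_\mu$, and it is then $\la{}^g\rho,\s\ra_{L_\mu}$. This gives uniqueness, and also (iii).
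\end{proof}

\subsection{Hecke algebras}\label{S2.3}

It remains to decompose the representations induced from cuspidal pairs.

\begin{Theorem}\label{hecke}
Let $(\bL,\rho)$ be a cuspidal pair in $\bH$. There is a $2$-cocycle $\gamma$ on $W(\bL,\rho)$ such that
$$
\End_H(i_\bL(\rho))\simeq\C[W(\bL,\rho),\gamma].
$$
In particular, the irreducible constituents of $i_\bL(\rho)$ are parametrized by the simple modules of this twisted group algebra, and their multiplicities are the dimensions of these modules.
\end{Theorem}

\begin{proof}
We prove this when $\rho$ lies over $\th$, for a triple $(\bH,\bA,\th)$, by induction on $\dim\bH/\bA$. The theorem is the case $\bA=1$.

Suppose first that there is an isotropic subgroup $\bB\ne\bA$. Write $\bL=\bL_\l$, choose $\ph\in\Theta^\l$ with $\rho_\ph\ne0$, and put $\bL'=\bL\cap\bH^\ph$. By Lemma~\ref{clifford}(ii), the algebra is unchanged when $(\bH,\bL,\rho)$ is replaced by $(\bH^\ph,\bL',\rho_\ph)$.

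If $\mu$ is a cocharacter of $\bL'$ with $r'_\mu(\rho_\ph)\ne0$, then $r_\mu(\rho)\ne0$ by Lemma~\ref{clifford}(i), so $\mu$ is central in $\bL$. Conversely, a central cocharacter of $\bL$ takes values in $\bH^\ph$, by (C1) and Lemma~\ref{fixed}. Thus $\rho_\ph$ is cuspidal, and $\bL$, $\bL'$ have the same maximal central split torus. It follows that $W(\bL',\rho_\ph)$, formed in $H^\ph$, embeds in $W(\bL,\rho)$. The two groups have the same order by Corollary~\ref{series}(iii), and the inductive hypothesis applies.

We may now assume that the triple is non-degenerate. By Proposition~\ref{HL}, $\rho$ satisfies~\eqref{ucusp} and $i_\bL(\rho)\simeq I_C$, for a fixed chamber $C$. Call a wall \emph{relevant} if it is as in Lemma~\ref{wall}(ii). The group $W(\bL,\rho)$ permutes the relevant walls, and the reflections in them generate a normal subgroup $W^0$. Let $C^+$ be the component of the complement of the relevant walls which contains $C$.

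By \cite[Ch.~V, \S3]{Bou}, $W^0$ is a Coxeter group on the reflections in the walls of $C^+$, and $W(\bL,\rho)=W^0\rtimes\Omega$, where $\Omega$ is the stabilizer of $C^+$. Let $l(w)$ be the number of relevant walls between $C$ and $wC$. This extends the length function of $W^0$.

We claim that
\begin{equation}\label{relevant}
J_{C_3C_2}J_{C_2C_1}\sim J_{C_3C_1}
\end{equation}
whenever no relevant wall separates $C_2$ from both $C_1$ and $C_3$. We argue by induction on the distance from $C_2$ to $C_3$. Let $C_2'$ be the next chamber on a minimal gallery from $C_2$ to $C_3$. If the wall between $C_2$ and $C_2'$ does not separate $C_2$ from $C_1$, then $J_{C_2'C_2}J_{C_2C_1}=J_{C_2'C_1}$ by~\eqref{gallery}. If it does, it is not relevant, and $J_{C_2C_1}=J_{C_2C_2'}J_{C_2'C_1}$; so the same relation holds up to a scalar, by Lemma~\ref{wall}(i). In both cases we may replace $C_2$ by $C_2'$, and the claim follows.

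From~\eqref{relevant} we obtain $T_wT_{w'}\sim T_{ww'}$ whenever $l(ww')=l(w)+l(w')$. Let $s$ be a simple reflection of $W^0$, and choose a chamber $C_1\subset C^+$ with a face in its wall. By~\eqref{relevant},
$$
T_s\sim J_{C_1C}^{-1}\,(J_{C_1,sC_1}\,n_s)\,J_{C_1C}.
$$
So Lemma~\ref{wall}(ii) allows us to normalize $T_s$ to be diagonalizable with spectrum $\{q_s,-1\}$, where $q_s>1$. No other multiple of $T_s$ has a spectrum of this form.

Let $X=T_sT_t\cdots$ and $X'=T_tT_s\cdots$ be the two sides of a braid relation, so that $X=cX'$ for some scalar $c$. We have $T_sX'=XT_u$, where $u$ is $s$ or $t$, and so $X^{-1}T_sX=cT_u$. Comparing spectra gives $c=1$ and $q_s=q_u$. In the same way, $T_\omega T_sT_\omega^{-1}=T_{\omega s\omega^{-1}}$ for $\omega\in\Omega$. Finally, $T_\omega T_{\omega'}=\gamma(\omega,\omega')T_{\omega\omega'}$, for a $2$-cocycle $\gamma$ on $\Omega$.

Since the $T_w$ form a basis, $\End_H(I_C)$ is the crossed product of $\C[\Omega,\gamma]$ with the Iwahori--Hecke algebra of $W^0$ with parameters $q_s$. Replace each of the distinct values of the $q_s$ by an indeterminate. The resulting algebra has the two semisimple specializations $\End_H(I_C)$ and $\C[W(\bL,\rho),\gamma]$, where $\gamma$ is inflated from $\Omega$. They are isomorphic by Tits' deformation theorem \cite[Theorem~7.4.6]{GP}.
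\end{proof}

\subsection{Groups over finite rings}\label{S2.4}

Let $R$ be a finite commutative local ring with residue field $k$. Let $\cG$ be a split reductive group scheme over $R$, with split maximal torus $\mathcal T$ and Weyl group $W$. The Greenberg functor~\cite{Gr} gives a connected algebraic group $\bH$ with $H=\cG(R)$. It is an extension of $\cG_k$ by a connected unipotent group. Teichm\"uller representatives identify $X_*(\mathcal T)$ with the cocharacter group of a maximal split torus of $\bH$, whose Weyl group is $W$.

An element $\l\in X_*(\mathcal T)$ defines a Levi subgroup of $\cG$ and two opposite unipotent radicals. By the congruence filtration, $\l$ acts on their Greenberg transforms with zero, positive and negative weights respectively. Counting dimensions, we see that these transforms are $\bL_\l$, $\bU_\l$ and $\bU_{-\l}$. So $i_\l$ and $r_\l$ are the functors considered in~\cite{CMO1}.

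Now let $\l,\mu\in X_*(\mathcal T)$. The set $L_\mu\bs\cD/L_\l$ parametrizes the $L_\mu$-classes of those conjugates of $\l$ which take values in $\bL_\mu$. By the conjugacy of maximal split tori in $\bL_\mu$ and in $\bH$, it is in bijection with $W_{L_\mu}\bs W/W_{L_\l}$. We have proved:

\begin{Theorem}\label{rings}
Let $L$ and $M$ be the groups of $R$-points of two Levi subgroups of $\cG$ containing $\mathcal T$. The functors $i_L^H$ and $r_L^H$ for $H=\cG(R)$ are independent of the choice of parabolic subgroup, and
$$
r^H_M\circ i^H_L\simeq\bigoplus_{w\in W_M\bs W/W_L} i^M_{M\cap{}^wL}\circ r^{{}^wL}_{M\cap{}^wL}\circ\mathrm{Ad}(w).
$$
The irreducible representations of $\cG(R)$ are partitioned into Harish-Chandra series, as in Corollary~\ref{series} and Theorem~\ref{hecke}.
\end{Theorem}

For the general linear groups this can be made explicit. Let $\mathcal R$ be the direct sum, over $n\ge0$, of the Grothendieck groups of the groups $GL_n(R)$. Induction and restriction for the subgroups $GL_a(R)\times GL_b(R)$ give $\mathcal R$ a product and a coproduct.

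\begin{Corollary}\label{psh}
\begin{enumerate}
\item $\mathcal R$ is a PSH-algebra. The irreducible representations of $GL_n(R)$ are in bijection with the partition-valued functions $\rho\mapsto\kappa_\rho$, on the set of irreducible cuspidal representations of all the groups $GL_d(R)$, such that $\sum_\rho d(\rho)\,|\kappa_\rho|=n$. Here $\rho$ is a representation of $GL_{d(\rho)}(R)$.
\item Let $c_n$ be the number of irreducible cuspidal representations of $GL_n(R)$, and let $a_n$ be the number of conjugacy classes which meet no proper Levi subgroup. Then $a_n=\sum_{d\mid n}c_d$.
\end{enumerate}
\end{Corollary}

\begin{proof}
(i) The product and coproduct are adjoint, and have non-negative structure constants in the basis of irreducible representations. They are associative and coassociative by~\eqref{trans} and Corollary~\ref{series}(i).

Take $L=GL_a(R)\times GL_b(R)$ and $M=GL_{a'}(R)\times GL_{b'}(R)$ in Theorem~\ref{rings}. The double cosets are indexed by the $2\times2$ matrices of non-negative integers with row sums $a,b$ and column sums $a',b'$. The formula then says exactly that the coproduct is multiplicative. So $\mathcal R$ is a PSH-algebra, and its primitive irreducible elements are the cuspidal representations. By Zelevinsky's structure theorem \cite[Ch.~I]{Z}, it is a tensor product of copies of the ring of symmetric functions, one for each such element. This gives the bijection.

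(ii) By (i), the generating series for the number of irreducible representations is $\prod_{d,j\ge1}(1-t^{dj})^{-c_d}$. Conjugacy classes correspond to $R[x,x^{-1}]$-modules which are free of finite rank over $R$. By the Krull--Schmidt theorem, their generating series is $\prod_{n\ge1}(1-t^n)^{-a_n}$. The two series are equal, and we compare exponents.
\end{proof}

\begin{Remarks}
\begin{enumerate}
\item The functors $r_\l$ commute with inflation from $\cG(\o/\p^r)$ to $\cG(\o/\p^{r+1})$, and so do the $i_\l$, by Lemma~\ref{clifford}. Hence Theorem~\ref{rings} and Corollary~\ref{psh}(i) hold for the smooth representations of $\cG(\o)$.
\item Theorems~\ref{mackey} and~\ref{hecke} apply in the same way to any smooth affine group scheme over $\o$. In particular, they give a Harish-Chandra theory for every parahoric subgroup of every reductive group over a nonarchimedean local field, split or not.
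\item We have not determined the cocycle $\gamma$, and we do not construct the cuspidal representations. The classification of the irreducible representations of $\cG(R)$ is reduced here to these two problems; for $GL_n(R)$, only the second remains.
\end{enumerate}
\end{Remarks}

\end{document}
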